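\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\Q_p}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\BC}{\mathcal{BC}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
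\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ra}{\rightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\WLE}{W(\oo_L)_E}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\title{Jacobians of Covers of the Fargues-Fontaine Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a Jacobian to every finite cover of the Fargues-Fontaine curve and prove the analogue of Raynaud's uniformization theorem. For a cover of genus $g$, the Jacobian is a proper, cohomologically smooth group diamond, and it is the quotient by a $\Zp$-lattice of the perfectoid cover of a $g$-dimensional abeloid variety in characteristic $p$. This determines the Hitchin fibers on the curve whose spectral cover is connected and normal. Unlike classical Jacobians, these need not be algebraic or self-dual.
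\end{abstract}

\maketitle

\section{Introduction}

The Fargues-Fontaine curve $X$ is attached in \cite{FF} to a $p$-adic field $E$ and an algebraically closed perfectoid field $L$ of characteristic $p$. It is not of finite type over any field, but locally it behaves like a rigid analytic curve. Kedlaya showed that the extended Robba rings from which it is glued are strongly noetherian \cite{NP}. Wear described their adic spectra and proved that they are excellent \cite{Wear}, with the aim of carrying theorems of rigid geometry over to $X$.

The main global theorem about a rigid analytic curve is the uniformization of its Jacobian, due to Raynaud and to Bosch and L\"utkebohmert \cite{BL,Lut}. The curve $X$ has trivial Jacobian, and Fargues used its Picard stack to reprove local class field theory \cite{Far}. Nontrivial Jacobians can only come from ramified covers of $X$. Such covers occur in the study of constructible sheaves on the curve \cite{Bar}. They also occur in the work of Fong \cite{Fong}, who defines Higgs bundles on $X$ and relates the Hitchin fibers to line bundles on spectral covers, as a step towards a Langlands duality for Hitchin systems. To our knowledge, no representability or structure theorem has been published for the Picard functor of a ramified cover. The theory of Picard schemes doesn't apply: the functor lives over $L$, while the cover has characteristic zero and is glued to itself along Frobenius.

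In this paper, we determine this functor for every finite cover. Let $Z\ra X$ be a normal cover of degree $d$ with field of constants $E$, and let $2g$ be the degree of its ramification divisor. Let $J$ be the sheaf of line bundles of degree zero on $Z$. Our main result, Theorem \ref{main}, gives an abeloid variety $A$ of dimension $g$ over $L$ and an exact sequence
$$0\longrightarrow \Zp^{\,2g+(d-1)[E:\Qp]}\longrightarrow \varprojlim_{[p]}A\longrightarrow J\longrightarrow 0.$$
The middle term is the perfectoid cover studied in \cite{BGH}. It follows that $J$ is a proper, cohomologically smooth diamond of dimension $g$. The lattice has rank greater than $2g$ when $d>1$, so $J$ is not then the diamond of an abeloid variety over $L$ or over any untilt of $L$.

One part of the classical picture fails. The period matrix of $A$ need not be symmetric, and we give a double cover of genus $2$ for which $A$ is not isogenous to its dual (Theorem \ref{nopol}). So $A$ can't be taken to be an abelian variety. The self-duality of Hitchin fibers, on which Langlands duality for $\mathrm{GL}_n$ Hitchin systems rests, doesn't carry over to $X$ in its usual form.

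The proof has four steps. We first show that $J$ is proper and that multiplication by $n$ is finite \'etale, using an Abel-Jacobi map and results of Fargues and Scholze \cite{FS}. Next we enlarge $L$ until the Berkovich space of $X$ has no points of types $3$ or $4$, and build a semistable model of $Z$ by hand. Here we adapt methods used for curves over a valued field by Kuhlmann \cite{Kuh}, Temkin \cite{Tem} and Ducros \cite{Duc}.

We then study line bundles on the model. A line bundle with a compatible system of $p$-power roots lifts uniquely through nilpotent thickenings, a principle also used in \cite{SW} and \cite{Heu1}. This lets us pass from characteristic $p$ to mixed characteristic, and gives a map to $J$ from the universal cover of a semi-abelian variety. Its periods are computed on the dual graph as in \cite{BR}, with a twist coming from Frobenius.

Finally, we show that this map is surjective and find its kernel by counting dimensions and heights of Banach-Colmez spaces. A rigidity argument descends the result to the original field $L$.

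\section{Gauss points}

Let $E$ be a finite extension of $\Qp$ with uniformizer $\varpi$ and residue field $\Fq$. Let $L\supset\Fq$ be an algebraically closed field, complete for a nontrivial real valuation $v$. Write $\oo_L$, $\mm_L$ and $k$ for its valuation ring, maximal ideal and residue field, and fix a section $k\subset\oo_L$. The letter $t$ always denotes a nonzero element of $\mm_L$.

For a perfectoid space $S$ over $L$, we have the adic spaces $Y_S$ and $X_S=Y_S/\varphi^\Z$ of \cite[Chapter II]{FS}. We drop the subscript when $S=\Spa L$, and use GAGA to identify vector bundles on the adic and schematic curves. A rank one point $y$ of $Y$ is normalized so that $v_y([a])=v(a)$, and then Frobenius scales $v_y(\varpi)$ by $q$. Bounding $v_y(\varpi)$ above and below cuts out the spectrum of an extended Robba ring. A \emph{meromorphic function} will be an element of the fraction field of such a ring, for bounds wide enough to include the points under discussion.

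In this section, we recall the shape of the Berkovich space of $Y$ and show that its residue fields have no defect.

\begin{definition}\label{large}
The field $L$ is \emph{large} if it is spherically complete with value group $\R$.
\end{definition}

Every $L$ has a large extension with the same residue field. We assume that $L$ is large for the rest of the section. Given $a,b,c\in\mm_L$ with $b,c\neq0$, put $\xi=\varpi-[a]$ and define the $[t]$-adically complete rings
$$B=\WLE\langle T\rangle/([b]T-\xi),\qquad B'=B\langle T'\rangle/(TT'-[c]).$$
These are models of a disc and an annulus. They have no $[t]$-torsion, and for $v(t)$ small we have
$$B/[t]=(\oo_L/t)[T],\qquad B'/[t]=(\oo_L/t)[T,T']/(TT').$$
The generic point of $\Spec k[T]$ defines a \emph{Gauss point} $y$, with $v_y(\xi)=v(b)$. Its completed residue field $\cH(y)$ has value group $\R$, and
\begin{equation}\label{resfield}
\cH(y)^\circ/[t]=k(T)\otimes_k\oo_L/t.
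\end{equation}
The annulus has two boundary points $y,y'$. When we write $[y,y']$ for the segment joining them, in either order, we name the coordinates so that $v_y(T)=0$ and $v_{y'}(T)=v(c)$. We call $v(c)$ the length of the segment. The reduction at $y$ of a nonzero function is defined after scaling by a Teichm\"uller element.

\begin{lemma}\label{tree}
The following statements hold.
\begin{enumerate}
\item The Berkovich space of $Y$ is a tree, and each of its points is classical or a Gauss point. The Berkovich space of $X$ is compact, and the Gauss points with $a=0$ map onto a circle in it.
\item The directions at a Gauss point $y$ are indexed by $\PP^1(k)$. The valuation of a nonzero meromorphic function $h$ is continuous and piecewise affine along segments. Its slope in a direction at $y$ is the order of vanishing of the reduction of $h$.
\item The inward slopes at the ends of an open disc or annulus add up to the number of zeros minus the number of poles of $h$ inside.
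\end{enumerate}
\end{lemma}

\begin{proof}
See \cite[Chapters 2--3]{FF}, \cite[Section 8]{NG} and \cite[Section 3]{Wear}. As for polynomials, one factors $h$ into a unit and powers of elements $\varpi-[a]$. Points of type $3$ are excluded by the value group. At a point of type $4$, the tilt of the completed algebraic closure of the residue field would be a proper immediate extension of $L$, so these are excluded too.
\end{proof}

The next result is the analogue of the stability theorem. Although $\cH(y)$ doesn't contain $L$, formula \eqref{resfield} is enough to put Kummer extensions in the normal forms of \cite{Kuh,Tem}.

\begin{prop}\label{stability}
Let $y$ be a Gauss point. The degree of a finite extension of $\cH(y)$ equals the degree of its residue field extension.
\end{prop}

\begin{proof}
We may assume that the extension is Galois and contains $\zeta_p$. The value group is divisible, so the inertia group is a $p$-group. By induction, we are reduced to the following claim. Let $M\ni\zeta_p$ be a finite extension of $\cH(y)$ for which the proposition holds, with residue field $\kappa$, and let $f\in M^\times$ not be a $p$th power. Then the residue field of $M(f^{1/p})$ is bigger than $\kappa$.

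The ring $M^\circ$ is finite free over $\cH(y)^\circ$. For $v(t)$ small its structure constants modulo $[t]$ lie in $k(T)$, so $M^\circ/[t]\cong\kappa\otimes_k\oo_L/t$. Put $\rho=\zeta_p-1$ and $\tau=v(\rho^p)$. We are free to multiply $f$ by $p$th powers, so assume $v(f)=0$. If the reduction of $f$ is not in $\kappa^p$ we are done. Otherwise we can take $f=1+[c]x$ with $v(x)=0$ and $s=v(c)>0$. The claim holds in two cases:
\begin{enumerate}
\item[(a)] If $s\geq\tau$, the equation for $(f^{1/p}-1)/\rho$ reduces to an Artin-Schreier equation, so the extension is unramified.
\item[(b)] If $s<\tau$ and the reduction of $x$ is not in $\kappa^p$, then $(f^{1/p}-1)/[c^{1/p}]$ reduces to a $p$th root of it.
\end{enumerate}

Suppose that $s<\tau$, and choose a $k$-linear complement $\kappa'$ to $\kappa^p$. Write $x\equiv h^p+x'$ modulo $[t]$, with $x'$ lifting an element of $\kappa'\otimes\oo_L/t$. Then $f/(1+[c^{1/p}]h)^p$ equals $1+[c]x'$ up to an error of valuation at least
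$$s'=\min\{s+v(t),\ 2s,\ v(p)+s/p\},$$
and $s<s'<\tau$. If $v([c]x')<s'$ we are in case (b). If not, we have increased $s$ to at least $s'$. The iterates of $s\mapsto s'$ tend to $\tau$. We may therefore assume that $f=1+\rho^px$ with $v(x)>-\eta$, where $0<2\eta<\min\{v(t),v(\rho)\}$.

For $v(h)>-\eta/p$, dividing $f$ by $(1+\rho h)^p$ replaces $x$ by $x-h^p+h$ modulo $M^\circ$. Modulo $M^\circ$, the element $x$ is a finite sum $\sum x_i\otimes a_i$ with $x_i\in\kappa$ and $a_i\in L$, $v(a_i)>-\eta$. We can thus replace a term $w^p\otimes a$ by $w\otimes a^{1/p}$, and we can remove a term $1\otimes a$ by solving $b^p-b=a$ in $L$. Now $\kappa$ is the function field of a curve over $k$. Let $D\geq0$ be a divisor bounding the poles of the $x_i$, and put $W_j=H^0(\lfloor D/p^j\rfloor)$. Then $W_j\cap\kappa^p=W_{j+1}^p$, and $W_j=k$ for large $j$. Choose complements $W'_j$ to $W_{j+1}^p$ in $W_j$ with $W'_{j+1}\subset W'_j$. After finitely many replacements all the $x_i$ lie in $W'_0$. As $W_0'\cap\kappa^p=0$, we are in case (a) or (b).
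\end{proof}

\section{The Picard functor}

In this section $L$ need not be large. We define the Jacobian and prove the properties that don't require a model. We use the language of diamonds from \cite{ECD}, and all sheaves are v-sheaves on perfectoid spaces over $L$.

\begin{hypothesis}\label{hyp}
Let $Z$ be an integral normal scheme with a finite surjective map of degree $d$ to the schematic curve, and assume that $H^0(Z,\cO)=E$.
\end{hypothesis}

The last condition costs nothing. In general $H^0(Z,\cO)$ is a finite extension $E'$ of $E$, and $Z$ covers $X\otimes_EE'$, which is the curve for $E'$.

Let $\cA$ be the direct image of $\cO_Z$. The trace splits off $\cO_X$. The complement has no sections, so its slopes are negative. We define the \emph{genus} of $Z$ to be $g=-\deg\cA$. The discriminant shows that $2g$ is the degree of the ramification divisor. The completion of $\cA$ at a closed point is a product of rings obtained by adjoining roots of $\xi$, so Hypothesis \ref{hyp} is preserved when $L$ is enlarged.

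\begin{definition}\label{picdef}
A \emph{line bundle on $Z_S$} is a vector bundle $\cL$ of rank $d$ on $X_S$ with an action of $\cA$. Its \emph{degree} is $g$ plus its degree on $X_S$. The \emph{Jacobian} $J$ is the sheaf associated to the presheaf of isomorphism classes of line bundles of degree zero.
\end{definition}

Over a geometric point, $\cL$ is a torsion-free sheaf of rank one on a Dedekind scheme, so it is a line bundle in the usual sense. Every maximal ideal of a complete Tate ring is the support of a point, so Nakayama's lemma shows that $\cL$ is always an invertible $\cA$-module. Hence $J$ is a sheaf of groups. The stack of line bundles of degree zero is a gerbe over $J$ for the group $\underline{E^\times}$. This group has no higher cohomology on a strictly totally disconnected space \cite[Section 14]{ECD}, so on such spaces no sheafification is needed. In particular, $J(L)=\Pic^0(Z)$.

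Let $Z_Y\ra Y$ be the finite cover defined by $\cA$, which is an adic space by \cite{NP}. It is connected. Indeed, if it had $m$ components, the Frobenius invariant locally constant functions with values in the maximal unramified extension of $E$ would form an $m$-dimensional subspace of $H^0(X,\cA)$. A point $x\in Z_Y^\diamond(S)$ gives a Cartier divisor $S^\sharp\subset X_S$ and a surjection $\cA_S\ra\cO_{S^\sharp}$. The kernel is a line bundle $\cO(-x)$ of degree $-1$. Fixing a classical point $x_0$, we get the \emph{Abel-Jacobi map}
$$Z_Y^\diamond\ra J,\qquad x\mapsto\cO(x-x_0).$$

\begin{prop}\label{proper}
The sheaf $J$ is proper over $L$, and it is generated by the image of the Abel-Jacobi map.
\end{prop}

\begin{proof}
Let $\cL$ have degree zero on $Z_S$. A section which is nonzero at every geometric point of $S$ is a trivialization. So the pullback to $S$ of the zero section of $J$ is $(\BC(\cL)\setminus\{0\})/\underline{E^\times}$, where $\BC(\cL)$ is the sheaf of global sections. This is proper over $S$ by \cite[Proposition II.2.16]{FS}, so $J$ is separated.

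At a geometric point, $\cL(gx_0)$ has degree zero on $X$, so it has a nonzero section. Hence $\cL$ is a sum of $g$ values of the Abel-Jacobi map. We can take the $g$ points in a quasi-compact open subset of $Z_Y$ containing a fundamental domain in its interior. A quasi-compact map which is surjective on points is surjective \cite[Lemma 12.11]{ECD}, so $J$ is quasi-compact. Vector bundles on the curve over $\Spa(R,R^+)$ don't depend on $R^+$, which gives the valuative criterion of \cite[Proposition 18.3]{ECD}.
\end{proof}

\begin{lemma}\label{spread}
Let $S$ be strictly totally disconnected, let $S_\infty$ be a connected component, and let $\cL$ be a line bundle of degree zero on $Z_S$. Let $n\geq1$.
\begin{enumerate}
\item If $\cL^n$ is trivial and $\cL$ is trivial over $S_\infty$, then $\cL$ is trivial over a neighborhood of $S_\infty$.
\item If $\cL$ is an $n$th power over $S_\infty$, then it is an $n$th power over a neighborhood of $S_\infty$.
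\end{enumerate}
\end{lemma}

\begin{proof}
A line bundle consists of an invertible $\cA$-module over a fundamental annulus and a gluing isomorphism over a boundary circle. The rings of definition of these affinoids for $S_\infty$ are the completed direct limits of those for its open and closed neighborhoods. So idempotent matrices and isomorphisms over $S_\infty$ can be approximated over a neighborhood, and an element which is small over $S_\infty$ is small over a neighborhood. We also use that an element close to $1$ has a unique $n$th root close to $1$.

For (1), choose trivializations $\tau$ of $\cL^n$ and $s$ of $\cL|_{S_\infty}$. Scaling $\tau$ by an element of $E^\times$, we can assume $s^n=\tau$. Approximate $s$ by a generator $s'$ on the annulus, and multiply $s'$ by a root of $\tau/s'^n$ so that $s'^n=\tau$. The gluing unit for $s'$ is then an $n$th root of unity close to $1$, so it is $1$.

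For (2), extend the root to a line bundle $\mathcal{M}$ over a neighborhood. Approximating a trivialization of $\cL\otimes\mathcal{M}^{-n}$ over $S_\infty$, we see that this bundle is free on the annulus with a gluing unit close to $1$. That unit is an $n$th power.
\end{proof}

\begin{prop}\label{isogeny}
For $n\geq1$, multiplication by $n$ on $J$ is surjective, and its kernel is a finite constant group.
\end{prop}

\begin{proof}
By Proposition \ref{proper} and Lemma \ref{spread}(1), the diagonal of $J[n]$ is open and closed. Take a map $S\ra J[n]$ with $S$ and $S_\infty$ as in the lemma. As $L$ is algebraically closed, $S_\infty\times_LS_\infty$ is connected \cite[Lemma 14.6]{ECD}, so its two maps to $J[n]$ agree. The map from $S_\infty$ therefore comes from an $L$-point, and the same holds on a neighborhood. So $J[n]$ is constant, and it is finite because it is quasi-compact.

The image of $[n]$ is closed by Proposition \ref{proper}. A geometric point in the image has an $n$th root over the same field, because $J[n]$ is finite and constant. So the image is open by Lemma \ref{spread}(2). Its preimage in the connected space $Z_Y$ contains $x_0$, so it is all of $Z_Y$. We conclude by Proposition \ref{proper}.
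\end{proof}

\section{A semistable model}

In this section and the next two, $L$ is large. We construct a formal model of $Z$ by finding explicit local bases of $\cA$.

For a Gauss point $y$, write $\cA\otimes\cH(y)=\prod_{z}\cH(z)$ and put $v_y=\min_zv_z$. By Proposition \ref{stability}, the ring $\{v_y\geq0\}$ is free of rank $d$ over $\cH(y)^\circ$. A basis of it made of meromorphic sections of $\cA$ is called \emph{orthonormal at $y$}. The residue field of $\cH(z)$ is the function field of a smooth projective curve $C_z$ over $k$, and $C_y=\coprod C_z$ has degree $d$ over $\PP^1$.

Suppose that the points $c_i$ of $C_y$ over $T=0$ have ramification indices $m_i$. Filter their semilocal ring by $\min_i\ord_{c_i}/m_i$. The graded ring is $\prod_ik[u_i]$, with $T$ mapping to $(u_i^{m_i})_i$. It has the $k[T]$-basis $u_i^j$ for $0\leq j<m_i$, where $u_i^0$ is the $i$th idempotent.

\begin{definition}\label{good}
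An open disc in $Y$ with boundary $y$ is \emph{good} if some orthonormal basis at $y$ is a basis of $\cA$ at every classical point of the disc, and reduces to a basis of $\cO_{C_y}$ over the corresponding point of $\PP^1$.

A segment $[y,y']$ of length $v(c)$ is \emph{monomial} if there are meromorphic sections $f_{i,j}$ such that:
\begin{enumerate}
\item they form a basis of $\cA$ at every classical point of the open annulus;
\item they are orthonormal at $y$, and their reductions have leading terms $u_i^j$;
\item the $f_{i,j}/[c^{j/m_i}]$ are orthonormal at $y'$, the curve $C_{y'}$ is the disjoint union of the lines $u_i^{m_i}=T/[c]$, and these sections reduce to $u_i^j$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{localbases}
Let $y$ be a Gauss point.
\begin{enumerate}
\item All but finitely many directions at $y$ are good discs.
\item In each direction there is a segment $[y,y']$ all of whose subsegments are monomial, such that every disc branching off sideways at a point other than $y$ is good.
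\item Every classical point lies in a good disc.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take any orthonormal basis. It fails to be a basis at finitely many classical points, and its reduction fails at finitely many points of $\PP^1$.

For (2), choose meromorphic sections $f_\alpha$, for $\alpha=(i,j)$, with $v_y(f_\alpha)\geq0$ and with the required leading terms. They are orthonormal at $y$. Put $w_\alpha=j/m_i$. Let $h$ be the coefficient of $f_\gamma$ in $f_\alpha f_\beta$, let $\mu\in\{0,1,T\}$ be the corresponding structure constant of $\prod k[u_i]$, and put $w=w_\alpha+w_\beta-w_\gamma$. Then $v_y(h-\mu)\geq0$, and the image of $h-\mu$ in $k(T)$ vanishes to order greater than $w$. By Lemma \ref{tree}, we have $v_{y'}(h-\mu)>wv(c)$ when $v(c)$ is small.

The sections $f_\alpha/[c^{w_\alpha}]$ therefore span an $\cH(y')^\circ$-lattice which is closed under multiplication and has reduction $\prod k(u_i)$. The first property gives $v_{y'}\geq0$ on the lattice. As the reduction has no nilpotents, an element with nonzero reduction has $v_{y'}=0$. So the sections are orthonormal at $y'$. For $v(c)$ small they form a basis at all classical points with $0<v(T)\leq v(c)$, and their reductions form a basis over $\Gm$. This proves (2).

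For (3), let $\xi$ define the point and let $C$ be its residue field. The semilocal ring of $\cA$ there has graded ring $\prod C[u_i]$, with $\xi$ mapping to $(u_i^{m_i})_i$. Choose $f_\alpha$ as before, so that now $\mu\in\{0,1,\xi\}$ and $h-\mu$ vanishes at the point to order greater than $w$. At the Gauss point with $v(\xi)=v(b)$ we get $v(h-\mu)>wv(b)$ once $v(b)$ is large. The sections $f_\alpha/[b^{w_\alpha}]$ then show that the disc $v(\xi)>v(b)$ is good.
\end{proof}

\begin{prop}\label{skeleton}
There is a finite connected graph $\Gamma_X$ of Gauss points of $X$, containing the circle, whose edges are monomial and whose complement is a disjoint union of good discs.
\end{prop}

\begin{proof}
Let $\Gamma_0$ be the complement of the union of all good discs. It is compact and connected, contains the circle, and contains no classical points. By Lemma \ref{localbases}, a neighborhood of any $y$ in $\Gamma_0$ lies in finitely many segments of the kind in part (2). Finitely many of these segments cover $\Gamma_0$. So $\Gamma_0$ is a finite graph, and all but finitely many components of its complement are good.

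Let $D$ be one of the other components. It is an open disc covered by good discs. Any two discs are nested or disjoint, so $D$ is an increasing union of good discs. We can therefore add to $\Gamma_0$ a segment as in part (2) which enters $D$ and ends at the boundary of a good disc. Doing this for each $D$ and subdividing gives $\Gamma_X$.
\end{proof}

Any subdivision of $\Gamma_X$ has the same properties, and we assume that the circle has at least three vertices. Let $\Gamma$ be the graph whose vertices are the points $z$ over the vertices of $\Gamma_X$. It has one edge $e$ for each edge $[y,y']$ of $\Gamma_X$ and each index $i$, and we give it the length $\ell_e=v(c)/m_i$. Lengths depend on the choice of a lift to $Y$.

Open subsets of the formal spectra of the rings $B$ and $B'$ glue to a $p$-adic formal model $\cX$ of $X$. It has a projective line for each vertex of $\Gamma_X$ and a node for each edge. Let $\cA^+\subset\cA$ be the sheaf on $\cX$ of sections with $v_y\geq0$ at the vertices $y$, and let $\cZ$ be its formal spectrum.

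\begin{prop}\label{model}
The formal scheme $\cZ$ is finite over $\cX$. Its reduced special fiber $\overline{Z}$ is a nodal curve with components $C_z$ and dual graph $\Gamma$. On any quasi-compact open subset of the pullback to $Y$, the reduction of $\cZ$ modulo $[t]$ is isomorphic to $\overline{Z}\otimes_k\oo_L/t$ for $v(t)$ small.
\end{prop}

\begin{proof}
Near a smooth point of $\cX$, the basis of the corresponding good disc is a basis of $\cA^+$. Near a node, Definition \ref{good} gives
$$\cA^+=\bigoplus_{i,j}I_{j/m_i}f_{i,j},\qquad I_w=\{h: v_y(h)\geq0,\ v_{y'}(h)\geq-wv(c)\}.$$
The module $I_w$ is generated by $1$ and $T'/[c^w]$. It is free if $w=0$. If $0<w<1$ and $v(t)$ is small, then $I_w/[t]$ is the direct sum of the structure sheaves of the two branches. So $\cA^+/[t]$ is flat and finitely presented over $\oo_L/t$. The last statement follows because $k$ is the direct limit of the rings $\oo_L/t$.

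The reduction of $\cA^+$ modulo $\mm_L$ embeds in $\cO_{C_y}\times\cO_{C_{y'}}$. For $j>0$, the section $f_{i,j}$ reduces to zero on $C_{y'}$. The section $f_{i,j}T'/[c^{j/m_i}]$ reduces to zero on $C_y$ and to $u_i^{j-m_i}$ on $C_{y'}$. So the image consists of the pairs of functions which take the same value at $c_i$ and at $u_i=\infty$, for each $i$.
\end{proof}

The graph $\Gamma$ is connected, since idempotents lift from $\overline{Z}$ to $\cZ$. The proposition also shows that a nonzero germ of $\cO_\cZ[1/p]$ is a Teichm\"uller multiple of a germ of $\cO_\cZ$ with nonzero reduction. So it lies in $\cO_\cZ$ exactly when $v_z\geq0$ for the components through the point.

\begin{lemma}\label{units}
The model has the following properties.
\begin{enumerate}
\item At a smooth point of $\overline{Z}$, every unit of $\cO_\cZ[1/p]$ is $[a]$ times a unit of $\cO_\cZ$. At the node of an edge $e$ from $z$ to $z'$, it is $[a]u^n$ times a unit of $\cO_\cZ$. Here $v_z(u)=0$ and $v_{z'}(u)=\ell_e$, and the reductions of $u$ have a simple zero on $C_z$ and a simple pole on $C_{z'}$.
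\item A closed point of $Z$ which specializes to a smooth point of $\overline{Z}$ extends to a Cartier divisor on $\cZ$, of total degree one on $\overline{Z}$.
\item Let $\cZ'\ra\cZ$ come from a subdivision. Every line bundle on $\cZ'$ of degree zero on all components is pulled back from $\cZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the smooth case follows from the preceding remark applied to the unit and its inverse. At a node, take $u=T$ if $m_i=1$ and $u=f_{i,1}$ otherwise. In the second case $f_{i,1}f_{i,m_i-1}/T$ is a unit of $\cO_\cZ$ at this node, so $u$ is a unit of $\cO_\cZ[1/p]$. Given any unit $f$, divide by some $[a]u^n$ so that $v_z(f)=0$ and the reduction on $C_z$ has order zero at the node. One of $f^{\pm1}$ lies in $\cO_\cZ$. It doesn't vanish at the node, so it is a unit there.

For (2), the point gives a map $\cO_\cZ\ra\oo_C$ which is already surjective on $\WLE$. So some $w$ in its kernel lifts a local parameter. Near the point and for $v(t)$ small, $w$ is a nonzerodivisor modulo $[t]$ with quotient $\oo_L/t=\oo_C/t^\sharp$. By completeness, $\cO_\cZ/w=\oo_C$.

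For (3), the map contracts chains of lines to nodes. Let $W'$ be the preimage of a small affine open $W\subset\cZ$. The bundle is trivial on the reduction of $W'$, hence modulo $[t]$ for $v(t)$ small. We have $H^1(W',\cO/[t])=0$ and $H^0(W',\cO/[t])=H^0(W,\cO/[t])$. So the trivialization lifts to $W'$, and $\cO(W')=\cO(W)$.
\end{proof}

\begin{prop}\label{genus}
Let $g_z$ be the genus of $C_z$. Then $g=\sum_zg_z+b_1(\Gamma)-1$.
\end{prop}

\begin{proof}
We count the zeros and poles of a rational section $s$ of $\det\cA$ using Lemma \ref{tree}(3). At a vertex $y$, it reduces to a section of the determinant of the direct image of $\cO_{C_y}$, which has degree $\chi(\cO_{C_y})-d$. The degree of $\operatorname{div}s$ in a good disc is the order of this reduction at the corresponding point. On an edge, the reduction of $\bigwedge f_{i,j}$ has order $0$ at the end $y$ and order $-\sum_i(m_i-1)$ at the end $y'$. So the degree of $\operatorname{div}s$ in the annulus is the sum of the two orders of $s$ plus $\sum_i(m_i-1)$. Let $\cV$ and $\cE$ be the sets of vertices and edges of $\Gamma$. As $\Gamma_X$ has equally many vertices and edges, adding everything up gives $-g=\sum_z(1-g_z)-\#\cE=\#\cV-\#\cE-\sum_zg_z$.
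\end{proof}

\section{Line bundles on the model}

We now construct the map that will uniformize $J$. For a sheaf of abelian groups $H$, we write $\wt{H}=\varprojlim_{[p]}H$.

Remove one edge of the circle from $\Gamma_X$ and lift the remaining tree to $Y$. This fixes a $k$-structure on each $C_z$. Put $q_e=q$ for the edges of $\Gamma$ over the removed edge, and $q_e=1$ for the others. Orient each edge $e$ from a vertex $z$ to a vertex $z'$, taking $z$ to be the end whose lift has smaller $v(\varpi)$ when $q_e=q$. We measure $\ell_e$ on the lift of $e$ which meets the chosen lift of $z'$. Define
$$\partial:\Z^\cV\ra\Z^\cE,\qquad(\partial h)_e=h_{z'}-q_eh_z.$$

The kernel of $\partial$ on $\Gm^\cV$ is finite of order prime to $p$. To see this, cut the edges with $q_e=q$. A point of the kernel is constant on each remaining piece. Each piece maps onto the tree, so it contains the end $z'$ of a cut edge. Following cut edges backwards we reach a cycle, so every coordinate is killed by $q^m-1$ for some $m\geq1$. It follows that $\TT=\Gm^\cE/\partial\Gm^\cV$ is a torus of dimension $r=b_1(\Gamma)-1$.

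\begin{definition}\label{Gdef}
Consider the $k$-group classifying line bundles $\cL_z$ of degree zero on the $C_z$, each rigidified at a base point, with isomorphisms $\cL_{z'}|_e\cong(\cL_z|_e)^{\otimes q_e}$ at the nodes. Let $G$ be its quotient by $\Gm^\cV$, acting on the rigidifications.
\end{definition}

The group $G$ is an extension of $\prod_z\operatorname{Jac}(C_z)$ by $\TT$. It has dimension $g$ by Proposition \ref{genus}. Let $\GG$ be the analytification of $G\otimes_kL$, and let $G^+\subset\GG$ be the open subgroup with $G^+(R,R^+)=G(R^+)$. We also write $\TT$ for the analytic torus, on whose sheaf of points $p$ is invertible. Then $\wt\GG=(\wt{G}^+\times\TT)/\TT^+$. Taking valuations gives a surjection
$$\trop:\wt\GG(L)\ra N_\R=\R^\cE/\partial\R^\cV$$
with kernel $\wt{G}^+(L)$.

It is enough to define maps of sheaves on strictly totally disconnected spaces $S=\Spa(R,R^+)$. Let $\cZ_S$ be obtained from $\cZ$ by completed base change of the charts to $W(R^+)_E$. It has no $p$-torsion, because $R^+$ is flat over $\oo_L$. A line bundle on $\cZ_S$ gives one on $Z_S$. We say that it has \emph{multidegree zero} if it has degree zero on every $C_z$.

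\begin{prop}\label{lift}
The group $\wt{G}^+(S)$ is naturally the group of isomorphism classes of systems $(\cL_n)_{n\geq0}$ of line bundles of multidegree zero on $\cZ_S$ with isomorphisms $\cL_{n+1}^p\cong\cL_n$.
\end{prop}

\begin{proof}
Fix $t$ with $v(t)$ small. By Proposition \ref{model}, the curves $C_z\otimes_kR^+/t$ are closed subschemes of $\cZ_S$. Their union $\cZ_{S,t}$ is cut out by an ideal of definition. Its functions are the tuples $(f_z)$ with $f_{z'}=f_z^{q_e}$ at each node. The Frobenius pullback of a line bundle on $\Spec R^+/t$ is its $q$th power, and all \'etale covers of this scheme split. So by Milnor patching, $G(R^+/t)$ is the group of line bundles of multidegree zero on $\cZ_{S,t}$. Their automorphisms are the points of the kernel of $\partial$, on which $p$ is invertible. Hence systems on $\cZ_{S,t}$ are classified by $\varprojlim_{[p]}G(R^+/t)=\wt{G}^+(S)$.

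If $I$ is a nilpotent ideal killed by a power of $p$, then the sheaf $1+I$ is killed by a power of $p$. This sheaf governs the lifting of line bundles and of their isomorphisms. So systems lift uniquely through each thickening of $\cZ_{S,t}$ in $\cZ_S$, and we pass to the limit.
\end{proof}

Sending a system to the generic fiber of $\cL_0$ defines a homomorphism $\psi:\wt{G}^+\ra J$. To extend it to $\TT$, let $\cZ'$ be the model obtained by subdividing each edge at its midpoint. For $z\in\cV$, let $W_z\subset\cZ'$ be the union of $C_z$ and the adjacent new lines, with their far nodes removed. These open sets overlap in one copy of $\Gm$ for each edge. Given $b\in(R^\times)^\cE$, take trivial bundles with generators $1_z$ on the generic fibers of the $W_z$, and glue them by $1_{z'}=[b_e]1_z$. Rescaling the generators shows that the result depends only on the image of $b$ in $\TT$.

If the $b_e$ are units of $R^+$, then the $[b_e^{1/p^n}]$ define a system on $\cZ'_S$. Modulo an ideal of definition, it is the pullback of the system attached to $b$ by Proposition \ref{lift}. The two agree by uniqueness of lifts. We have therefore defined a homomorphism
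$$\psi:\wt\GG\ra J.$$

Let $\cP$ be the group of line bundles of multidegree zero on $\cZ$, and let $P$ be its image in $J(L)$. Define
$$\per:H_1(\Gamma,\Z)\ra N_\R,\qquad\gamma\mapsto(\gamma_e\ell_e)_e,$$
and let $\Lambda_0$ be the image.

\begin{prop}\label{periods}
The following statements hold.
\begin{enumerate}
\item We have $J(L)=P+\psi(\TT(L))$.
\item For $b\in\TT(L)$, we have $\psi(b)\in P$ if and only if $\trop(b)\in\Lambda_0$.
\item The group $\Lambda_0$ is a lattice of rank $r$ in $N_\R$, and the kernel of $\cP\ra P$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma \ref{units}(1) describes the extensions of $\psi(b)$ to line bundles on any subdivision of $\cZ'$. Such an extension is determined by the valuations of its local generators relative to the $1_z$. These form a piecewise affine function with arbitrary integer slopes, and the degree on a component is, up to a fixed sign, the sum of the outgoing slopes. If the function has value $h_z$ at $z\in\cV$, the only constraint is that the integral of its slope along $e$ equals $(\partial h)_e+v(b_e)$. Multidegree zero means that the slopes form a cycle $\gamma$, and the constraint becomes
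$$\gamma_e\ell_e=(\partial h)_e+v(b_e).$$
With Lemma \ref{units}(3), this proves (2).

Given a divisor of degree zero on $Z$, subdivide so that its points specialize to smooth points. By Lemma \ref{units}(2), its line bundle extends to the model with total degree zero. As $\Gamma$ is connected, the multidegree is the boundary of an integral $1$-chain. This chain gives the slopes of an extension of $\psi(b)$, for a suitable $b$. The quotient of the two bundles has multidegree zero, which proves (1).

Suppose that a real cycle $\gamma$ has $\gamma_e\ell_e=(\partial h)_e$ for all $e$. One solution is $h^0_z=v_z(\varpi)>0$, which comes from the extension $\varpi\cO_\cZ$ of the trivial bundle and so has integer slopes. Let $\mu=\max_zh_z/h_z^0$. Then $\mu h^0-h$ is nonnegative and vanishes at some vertex. Its outgoing slopes there add up to zero, so it vanishes at the neighboring vertices, and hence everywhere. The kernel of $\per\otimes\R$ is therefore a line spanned by an integral cycle. As $H_1(\Gamma,\Z)$ has rank $r+1$, the image is a lattice of rank $r$. Finally, the extensions of the trivial bundle with multidegree zero form the infinite cyclic group $\ker(\per)$, and its nonzero element $\varpi\cO_\cZ$ is trivial in $\cP$.
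\end{proof}

\begin{remark}\label{basechange}
Good discs and monomial edges remain so over any large extension $L'$ of $L$, and the new discs are good. So $\Gamma$, $G$, $\psi$ and $\Lambda_0$ are compatible with such extensions, and Proposition \ref{periods} holds for $L'$-points.
\end{remark}

\section{The logarithm}

Over a valued field, one would now know that $\cP$ is the group of points of a semi-abelian formal scheme, and in particular that it is divisible. We have no such formal scheme, and we use Banach-Colmez spaces in its place.

We recall what we need from \cite{Col} and \cite{LB}. Banach-Colmez spaces form a full abelian subcategory of the sheaves of $\Qp$-vector spaces. They have a \emph{dimension} and a \emph{height}, both additive in exact sequences. Those of dimension zero are the finite-dimensional $\Qp$-vector spaces, and their height is their usual dimension. There are two relevant examples:
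\begin{enumerate}
\item The universal cover $U(S)=\varprojlim_{[p]}G[p^\infty](R^+/t)$ is a subsheaf of $\wt{G}^+$. It has the dimension and height of $G[p^\infty]$, which are $g$ and $2g-r$.
\item The sheaf $H$ associated to $S\mapsto H^1(X_S,\cA)$ is connected. As $\cA/\cO_X$ has rank $d-1$, degree $-g$ and negative slopes, $H$ has dimension $g$ and height $-(d-1)[E:\Qp]$.
\end{enumerate}

Let $\cL$ be a line bundle on $\cZ_S$ with a power that is trivial on $\cZ_{S,t}$. Then some power $\cL^n$ is trivial modulo $p^2$, so it comes from a class in $H^1(\cZ_S,1+p^2\cO)$. The group $H^0(\cZ_S,\cO/p^2)^\times$ is torsion, because the kernel of $\partial$ on $\Gm^\cV$ is finite. So this class is unique up to torsion. Applying the isomorphism $\log:1+p^2\cO\ra p^2\cO$ and dividing by $n$ defines
$$\log\cL\in H^1(\cZ_S,\cO)[1/p]=H^1(X_S,\cA).$$
By construction, $\log\cL=0$ exactly when $\cL$ is torsion. Applying this to the bundle $\cL_0$ of Proposition \ref{lift} gives a homomorphism $\log:U\ra H$, which is $\Qp$-linear by continuity.

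\begin{prop}\label{HT}
There is an exact sequence
$$0\longrightarrow\underline{V}\longrightarrow U\xrightarrow{\ \log\ }H\longrightarrow0,$$
where $V$ is a $\Qp$-vector space of dimension $2g-r+(d-1)[E:\Qp]$. For every large $L'\supset L$, the kernel of $\psi$ on $\wt{G}^+(L')$ is the same group $\Phi\times K_1$, with $\Phi$ finite of order prime to $p$ and $K_1$ a $\Zp$-lattice in $V$.
\end{prop}

\begin{proof}
Work over $L'$, and let $K_0$ be the kernel of $\psi$ on $\wt{G}^+(L')$. The automorphism group $\oo_E^\times$ of a line bundle on $\cZ$ is compact, so Proposition \ref{lift} gives
\begin{equation}\label{limP}
\wt{G}^+(L')=\varprojlim_{[p]}\cP.
\end{equation}
By Proposition \ref{periods}(3), the map $K_0\ra T_pJ=\varprojlim J[p^n]$ has finite kernel. By Proposition \ref{isogeny}, $K_0$ has at most the cardinality of the continuum.

An element of the torsion-free group $U(L')$ is killed by $\log$ exactly when it has a nonzero multiple in $K_0$. So the number of $L'$-points of $\ker(\log)$ is bounded independently of $L'$. This forces $\ker(\log)$ to have dimension zero. Then the cokernel has dimension zero too, and it vanishes because $H$ is connected. Additivity of the height gives the dimension of $V$.

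The group $K_1=K_0\cap V$ is closed in $V$ because $J$ is separated. It spans $V$. It contains no line, as a line would map to zero in $T_pJ$. So it is a lattice. By Proposition \ref{periods}(3), there is an integer $n\geq1$ with $nK_0\subset U$, and so $nK_0\subset V$. We can take $n$ prime to $p$, since $p$ is invertible on $V$ and $\wt{G}^+$. Then $K_0$ lies in $V\times\wt{G}^+[n]$, which consists of $L$-points, and $K_0=\Phi\times K_1$.
\end{proof}

\begin{prop}\label{onto}
For every large $L'\supset L$, the map $\psi:\wt\GG(L')\ra J(L')$ is surjective. Its kernel $K$ doesn't depend on $L'$, and $K=\Phi\times K_1\times\Lambda$, where $\trop$ maps $\Lambda$ isomorphically onto a subgroup of finite index in $\Lambda_0$.
\end{prop}

\begin{proof}
Again work over $L'$. The image $\cP_1$ of $\wt{G}^+(L')$ in $\cP$ is divisible, so $\cP=\cP_1\oplus Q$ for some $Q$. We claim that $Q$ is finite. Given an element of $\cP$, we can change it by an element of $\cP_1$ to make it trivial on $\cZ_{S,t}$, since $G(\oo_{L'}/t)$ is divisible. By Proposition \ref{HT}, we can change it again to make its logarithm zero. So $Q$ is torsion. By \eqref{limP}, $Q$ has no nonzero $p$-divisible subgroup; in particular it is $p$-primary. The group $Q[p]$ is finite by Propositions \ref{isogeny} and \ref{periods}(3). This proves the claim.

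By Proposition \ref{periods}(1), the cokernel of $\psi$ is a quotient of $Q$. It is divisible by Proposition \ref{isogeny}, so it is zero. By Proposition \ref{periods}(2) and the claim, $\trop(K)$ has finite index in $\Lambda_0$. Choosing a splitting gives $\Lambda$. It follows that every element of the kernel over $L'$ has a nonzero multiple in the kernel over $L$. As multiplication by $n$ is finite \'etale on $\wt\GG$, the element is itself an $L$-point.
\end{proof}

\section{Uniformization}

We can now prove the main theorem, so we drop the assumption that $L$ is large. Recall that an \emph{abeloid variety} is a connected smooth proper rigid analytic group. The quotient of $\GG$ by a subgroup which $\trop$ maps isomorphically onto a lattice of full rank is an abeloid variety \cite{Lut}. For an abeloid variety $A$, the sheaf $\wt{A}$ is a quasi-compact separated perfectoid space \cite[Theorem 1]{BGH}.

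\begin{theorem}\label{main}
Let $L$ be any complete algebraically closed nonarchimedean field over $\Fq$, and let $Z$ be as in Hypothesis \ref{hyp}, of degree $d$ and genus $g$. There is an abeloid variety $A$ of dimension $g$ over $L$ and an exact sequence of sheaves
$$0\longrightarrow\underline{M}\longrightarrow\wt{A}\longrightarrow J\longrightarrow0,$$
where $M$ is a free $\Zp$-module of rank $2g+(d-1)[E:\Qp]$. It identifies $\wt{J}$ with $\wt{A}$ and $T_pJ$ with $M$.
\end{theorem}

\begin{proof}
First assume that $L$ is large. Project $\Phi$ and $\Lambda$ from $\wt\GG$ to $\GG$, and put $A=(\GG/\Phi)/\Lambda$. By \cite[Theorem 4.6]{BGH},
$$\wt{A}=\big(\wt\GG/\Phi\times\underline{\Lambda\otimes\Zp}\big)/\Lambda,$$
with $\Lambda$ embedded antidiagonally. So $M=K_1\times(\Lambda\otimes\Zp)$ embeds in $\wt{A}$, with quotient $\wt\GG/\underline{K}$. It has the stated rank by Proposition \ref{HT}. As $J$ is separated, $\psi$ induces a map $\wt{A}/\underline{M}\ra J$. Both sides are proper, and the map is bijective on points over all large fields by Proposition \ref{onto}. So it is an isomorphism \cite[Lemmas 12.5 and 12.11]{ECD}. The last sentence of the theorem follows because $p$ is invertible on $\wt{A}$ and $M$ is $p$-adically complete.

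In general, choose a large extension $L_1$ of $L$ with residue field $k$, and make the construction over $L_1$. The group $\wt\GG$ is defined over $L$, since $G$ is defined over $k$. It is enough to show that $\psi$ and the points of $K$ are defined over $L$. Then so is $A$, and exactness can be checked over $L_1$.

By v-descent and the separatedness of $J$, the map $\psi$ descends if it has the same pullback under any two $L$-embeddings of $L_1$ in a large field $L'$. Let $\chi:\wt\GG\ra J$ be the difference of two such pullbacks. Torsion points of $\wt\GG$ and of $J$ are defined over $L$, by Proposition \ref{isogeny} in the second case. So the closed subgroup $\ker\chi$ contains all torsion of order prime to $p$.

The space $\wt{G}^+$ over $L'$ is the generic fiber of a formal scheme with integral special fiber $\varprojlim_{[p]}G$. Exactly one point $\eta$ specializes to the generic point. The specialization of $\ker\chi\cap\wt{G}^+$ is pro-constructible, and it is dense because it contains the torsion. So $\eta\in\ker\chi$. After extending the field, every point of $\wt{G}^+$ is a difference of two points lying over $\eta$. Hence $\chi$ vanishes on $\wt{G}^+$.

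As $p$ is invertible on $\TT$, the restriction of $\chi$ to $\TT$ lifts uniquely to $\wt{J}=\wt{A}$. It is enough to show that the resulting map $\TT\ra A$ is zero. It vanishes on the closure of $\TT^+$, so it sends a small polyannulus around $\TT^+$ into a ball around the origin. There its coordinates are Laurent series with exponents in $\Z[1/p]$ which vanish on $\TT^+$, so they are zero. The polyannulus generates $\TT$, so $\chi=0$ and $\psi$ descends.

Suppose now that a point of $K$ had a coordinate outside $L$. Amalgamating many copies of $L_1$ over $L$, we would get a large field over which $\ker\psi$ has more than a continuum of points. This contradicts Proposition \ref{onto}.
\end{proof}

\begin{corollary}\label{smooth}
The Jacobian $J$ is a connected spatial diamond. It is proper and cohomologically smooth of dimension $g$ over $L$, at every prime other than $p$.
\end{corollary}

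\begin{proof}
The quotient of a quasi-compact separated perfectoid space by a free action of a profinite group is a spatial diamond \cite[Section 11]{ECD}. It is connected because $\wt\GG$ is. Only smoothness remains.

Choose $j$ so that $\cA(j)$ has positive slopes, and put $m=g+dj$. At a geometric point, a line bundle $\cL$ of degree at least $m$ contains $\cA(j)$, so it has positive slopes on $X$. In particular it is generated by two sections.

The Weil restriction of $\PP^1$ from $Z$ to $X$ is smooth and quasi-projective. Its sections over $X_S$ are the line bundles $\cL$ on $Z_S$ with two generating sections. Let $\mathcal{N}$ be the sheaf of sections of degree $m$. The tangent bundle along a section is $\cL^{2}$, which has positive slopes and has degree $2m-g$ on $X$. By the Jacobian criterion \cite[Theorem IV.4.2]{FS}, $\mathcal{N}$ is cohomologically smooth of dimension $2m-g$.

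The map $\mathcal{N}\ra J$ given by $\cL(-mx_0)$ is surjective. Locally on $J$, its source is the quotient by $\underline{E^\times}$ of an open subset of $\BC(\cL)^2$. So it is cohomologically smooth of dimension $2(m-g)$, by \cite[Proposition II.3.5]{FS} and \cite[Proposition 24.2]{ECD}. Smoothness descends along smooth surjections \cite[Proposition 23.13]{ECD}, and the difference of the dimensions is $g$.
\end{proof}

\begin{corollary}\label{torsion}
The group $\Pic^0(Z)$ is divisible. Its $n$-torsion is $(\Z/n)^{2g}$ if $n$ is prime to $p$, and $(\Z/n)^{2g+(d-1)[E:\Qp]}$ if $n$ is a power of $p$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the torsion is $A[n]$ in the first case and $M/nM$ in the second.
\end{proof}

\begin{corollary}\label{hitchin}
Fix a point of the Hitchin base for $\mathrm{GL}_d$ on $X$ whose spectral cover $Z$ satisfies Hypothesis \ref{hyp}. In each degree, the Hitchin fiber is an $\underline{E^\times}$-gerbe over the proper smooth diamond $\wt{A}/\underline{M}$.
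\end{corollary}

\begin{proof}
As in \cite{Fong}, a Higgs field with the given characteristic polynomial is the same as an action of $\cA$. So the fiber is the stack of line bundles of Definition \ref{picdef}.
\end{proof}

\section{A Jacobian with no polarization}

On a rigid analytic curve, the period pairing $\sum_e\gamma_e\gamma'_e\ell_e$ is symmetric, and this gives the principal polarization of the Jacobian. Here one of the two arguments is a cycle and the other is a linear form vanishing on the image of $\partial$. We end by showing that no symmetry survives.

\begin{theorem}\label{nopol}
Let $p$ be odd and let $L$ be large. There is a double cover $Z\ra X$ of genus $2$ such that no abeloid variety $A$ with $\wt{A}\cong\wt{J}$ is isogenous to its dual. In particular, no such $A$ is an abelian variety.
\end{theorem}

\begin{proof}
Choose positive real numbers $r_1,r_2,\ell_1,\ell_2$ which are linearly independent over $\Q$, with $r_1<r_2<qr_1$. Let $\Gamma_X$ be the circle with a leg of length $\ell_i$ attached at $v(\varpi)=r_i$, for $i=1,2$. Choose classical points $x_i,x_i'$ in two different discs at the tip of the $i$th leg, and a rational function $f$ on $X$ with divisor $x_1+x_2-x_1'-x_2'$.

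By Lemma \ref{tree}, $v(f)$ is constant along the legs and affine along the preimage of the circle in $Y$. As $f$ is Frobenius invariant, we can multiply it by a power of $\varpi$ so that $v(f)=0$ on $\Gamma_X$. Away from the tips, the reduction of $f$ is then a constant in $\Fq^\times$, which we scale to be $1$. At each tip, it has one simple zero and one simple pole.

Let $Z$ be the cover $w^2=f$. The basis $1,w$, or $1,w^{-1}$ near the poles, shows that all complementary discs are good. The basis $(1\pm w)/2$ shows that the edges are monomial. So all the $C_z$ are rational, and $\Gamma$ consists of two circles joined by two bridges. Hence $G=\TT$ has dimension $2$.

The involution of $Z$ acts on $N_\R$ by $-1$, as the invariant part is the corresponding space for $\Gamma_X$, which is zero. So we can compute the periods, up to rational changes of basis, with anti-invariant chains on one sheet. Its two arcs have lengths $r_2-r_1$ and $qr_1-r_2$. A cycle with coefficients $\alpha_1,\alpha_2$ on the arcs has coefficients $\alpha_2-\alpha_1$ and $\alpha_1-\alpha_2$ on the legs. A linear form vanishing on the image of $\partial$, with coefficients $\beta_1,\beta_2$ on the arcs, has coefficients $q\beta_2-\beta_1$ and $\beta_1-\beta_2$ on the legs. The matrix of the pairing is therefore
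$$\Pi=\begin{pmatrix}r_2-r_1+\ell_1+\ell_2&-q\ell_1-\ell_2\\-\ell_1-\ell_2&qr_1-r_2+q\ell_1+\ell_2\end{pmatrix}.$$
As $q\neq1$, its four entries are linearly independent over $\Q$.

By \cite[Theorems 1.2 and 1.4]{Heu2}, an isomorphism between the perfectoid covers of two abeloid varieties induces an isogeny of their semistable reductions, and matches the valuations of their period lattices after inverting $p$. So any $A$ with $\wt{A}\cong\wt{J}$ is a quotient of a torus, with period matrix $\Pi$ up to rational changes of basis. Its dual has the transposed matrix. An isogeny between them would give $\Pi^{\mathrm{t}}=D_1\Pi D_2$ with $D_1,D_2\in\mathrm{GL}_2(\Q)$. By linear independence, this identity would hold for every $2\times2$ matrix in place of $\Pi$. The identity matrix gives $D_2=D_1^{-1}$, so transposition would be a ring automorphism. This is a contradiction.
\end{proof}

\begin{remark}
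The cover in the proof is the spectral cover defined by a section of $\cO(4)$ with four simple zeros. So the failure of self-duality already occurs for Higgs bundles of rank $2$ twisted by $\cO(2)$.
\end{remark}

\end{document}
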